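# A Viscous Vesicle in Channel Flow: From a Confinement Threshold to a Lorenz Attractor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vesicles are a minimal mechanical model of red blood cells, and simulations indicate that a single vesicle in a steady Poiseuille flow can move chaotically without inertia. We prove that the two-dimensional model used in those simulations has a strange attractor. For a nearly circular, very viscous vesicle in a wide channel, the full free-boundary problem has an attracting three-dimensional invariant manifold, and we obtain the limiting equations on it in closed form. These equations have a sharp confinement threshold, below which every motion settles to a centered shape. Well above the threshold they have a Lorenz attractor, which carries over to the full problem for an open set of reduced areas, viscosity contrasts, flow strengths and confinements. No simulation or truncation of modes is used.

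## I. Introduction

A vesicle retains two mechanical features of a red blood cell: its membrane resists bending and cannot stretch. These suffice to produce many of the shapes seen in capillaries. In a Poiseuille flow the centered parachute can give way to an off-centered slipper [1], and walls add the lateral oscillations known as snaking [2].

Aouane, Thiébaud, Benyoussef, Wagner and Misbah [3] found numerically that snaking can undergo period doubling and become apparently chaotic. Their evidence consisted of time series, Poincaré sections and spectra. Later simulations treated modulated flows [4] and three-dimensional slippers, snaking and swirling [5]. On the analytical side, expansions about a circle or a sphere [6,7] have explained migration and steady shapes, including the competition of the second and third harmonics for the excess membrane. Well-posedness has also been studied [8]. Irregular motion has been reported for drops and cells in time-periodic flows [9], and Lorenz-like trajectories for self-propelled particles [10]. To our knowledge, chaos has not been proved for a passive vesicle in a steady flow.

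The present study gives such a proof for the model of Ref. [3]. We locate a state with three neutral modes, a situation known to favor Lorenz dynamics [11], and reduce the full problem to these modes. We then derive a threshold below which neither slippers nor oscillations exist. Finally we establish a Lorenz attractor. Unlike the chaos that follows a subharmonic cascade, it is not interrupted by windows of stable periodic motion. Our regime is asymptotic and does not include the parameter values simulated in Ref. [3].

## II. Theoretical Framework

### A. Membrane and flow

The membrane is a closed inextensible curve of length $\mathcal P$ and curvature $c$, with energy $\frac\kappa2\oint c^2ds$. It encloses an area $\pi R_0^2$. Both fluids obey the Stokes equations, with no slip on the membrane and on two walls a distance $W$ apart. As in Ref. [3], the parameters are

$$\tau=\frac{2\pi R_0}{\mathcal P},\quad \lambda=\frac{\eta_{in}}{\eta_{out}},\quad C_k=\frac{\eta_{out}R_0^3\dot\gamma}{\kappa},\quad C_n=\frac{2R_0}{W},$$

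where $\dot\gamma=4R_0v_{max}/W^2$. We set $R_0=\eta_{out}=\dot\gamma=1$. Then $\kappa=1/C_k$, the walls are at $y=\pm1/C_n$, and the imposed flow is $(C_n^{-2}-y^2)\mathbf e_x$. The position along the channel decouples and is ignored.

A nearly circular contour is written in polar coordinates about a center at height $Y$:

$$r=r_0+f(\theta),\qquad f=\sum_{n\ge2}(\operatorname{Re}f_n\cos n\theta+\operatorname{Im}f_n\sin n\theta).$$

The absence of $n=1$ fixes the center, and the area fixes $r_0$. The same notation is used for the harmonics of other functions. Reflection in the centerline acts as $(Y,f_n)\mapsto(-Y,\bar f_n)$.

We define the deformation amplitude $a$ by $1/\tau=1+2a^2$, so that the length constraint reads

$$\sum_n(n^2-1)|f_n|^2+O(f^3)=8a^2.\tag{1}$$

Write the mean tension as $\kappa(\sigma-\frac52)$ and let $E=\frac\kappa2\oint c^2ds+\kappa(\sigma-\frac52)\mathcal P$. For the pairing $\langle F,q\rangle=\int Fq\,d\theta$, the usual expansion [6] gives

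$$(\nabla E)_n=\kappa\left[(n^2-1)(n^2-4+\sigma)f_n+O(f^2)\right].\tag{2}$$

### B. Exact equations for shape and position

The determination of the tension is singular at the circle [8]. We avoid this difficulty by allowing uniform stretching at first and fixing $\sigma$ afterwards.

Let $T_fq=(q+q_0)\mathbf e_r+q_t\,\partial_\theta\mathbf x$ be the membrane velocity that changes $f$ at the rate $q$. The constant $q_0$ conserves the area, and the zero-mean function $q_t$ makes the stretching rate uniform. Any velocity with these two properties is uniquely a rigid motion plus $\lambda^{-1}T_fp$. If the rigid motion has lateral velocity $U$ and angular velocity $\Omega$, then

$$\frac{dY}{dt}=U,\qquad \frac{df_n}{dt}=in\Omega f_n+\frac{p_n}{\lambda}.\tag{3}$$

The vesicle is free of force and torque. By linearity,

$$U=U_r+\lambda^{-1}U_d[p],\qquad \Omega=\Omega_r+\lambda^{-1}\Omega_d[p],$$

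where $U_r$ and $\Omega_r$ refer to a freely suspended rigid body of the same shape. For an unbounded circle $U_d=0$, because harmonics $n\ge2$ do not couple to translation.

We now test the stress balance against all fields $T_fq$. The nonuniform part of the tension does no work on them, so

$$(\mathcal D_{in}+\lambda^{-1}\mathcal D_{out})\,p=F-\nabla E,\qquad \langle\nabla\mathcal P,p\rangle=0.\tag{4}$$

Here $\mathcal D_{in}$ and $\mathcal D_{out}$ are the dissipation operators at unit viscosity, and $\langle F,q\rangle$ is the power exerted on $T_fq$ by the traction on the rigid body. The second equation fixes $\sigma$ and restores inextensibility. Equations (3) and (4) are exact.

For the circle and $p=\cos n\theta$, the inner stream function is $[(n+1)r^n-(n-1)r^{n+2}]\sin n\theta/(2n)$. At $r=1$ its viscous traction vanishes and its pressure is $-2(n^2-1)\cos n\theta/n$. Hence

$$(\mathcal D_{in}p)_n=\frac{2(n^2-1)}{n}p_n\qquad(f=0).\tag{5}$$

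We take $f$ in the Sobolev space $H^{7/2}$, velocities in $H^{1/2}$ and forces in $H^{-1/2}$. All the hydrodynamic operators above are analytic in $(f,Y,C_n)$ near zero, for two reasons.

First, without walls, a compactly supported change of variables maps the contour onto the circle. The inner problem and the force-free outer problem become uniquely solvable variational problems with coefficients analytic in $f$.

Second, by scaling, the two-wall Green function is the sum of the Stokeslet, a constant, and an analytic function of $(C_n\mathbf x,C_n\mathbf x_0)$ that vanishes at the origin. The constant contains $\ln C_n$, but it drops out because the total force is zero. A wall reflection is thus an analytic operator of norm $O(C_n)$, and the series of reflections converges.

By Eq. (5), the operator on the left of Eq. (4) has an analytic inverse from $H^{-1/2}$ to $H^{1/2}$ for small $f$ and $1/\lambda$.

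### C. Hydrodynamic coefficients

*1. Unbounded circle.* Let $\mathbf v=(\psi_y,-\psi_x)$, with pressure $\Pi$ and vorticity $\omega=-\nabla^2\psi$. A free circle rotates at $\Omega_r=Y$. In the frame that translates and rotates with it,

$$\psi_0=-\tfrac14(r^3-2r+r^{-1})\sin\theta+\tfrac Y2(r^2-2+r^{-2})\cos2\theta+\tfrac1{12}(r^3-3r^{-1}+2r^{-3})\sin3\theta,$$

$$\Pi_0-i\omega_0=-2z+4iYz^{-2}-2z^{-3},\qquad z=re^{i\theta}.$$

In particular, $\omega_0=2\sin\theta-4Y\cos2\theta-2\sin3\theta$ on the circle.

The traction on a rigid contour is $-\Pi\mathbf n+\omega\mathbf t$. In both cases where we need $F$, we have $\oint\omega\,ds=0$. Let $\zeta$ be the zero-mean solution of $\partial_s\zeta=-\omega$. Integration by parts gives

$$\langle F,q\rangle=-\int(\Pi+\zeta c)(q+q_0)\,r\,d\theta.\tag{6}$$

For the circle, $\zeta_0=2\cos\theta+2Y\sin2\theta-\frac23\cos3\theta$, and therefore

$$F=\tfrac83\cos3\theta-6Y\sin2\theta.\tag{7}$$

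*2. First order in the deformation.* No slip requires $\psi_1=0$ and $\partial_r\psi_1=f\omega_0$ at $r=1$. The harmonic $n\ge1$ of $f\omega_0$ thus enters $\psi_1$ multiplied by $(r^{2-n}-r^{-n})/2$. For $n=1$ this is a uniform stream at infinity, so $U_r$ is half the coefficient of $\cos\theta$ in $f\omega_0$:

$$U_r=-Y\operatorname{Re}f_3-\tfrac12\operatorname{Im}f_4+O(f^2)\qquad(C_n=0).\tag{8}$$

Next take $f=a\cos3\theta$ and $Y=0$. The second harmonic of $f\omega_0$ is $-a\sin2\theta$, which contributes $-2az^{-2}$ to $\Pi-i\omega$. We add $f\partial_r(\Pi_0-i\omega_0)$ and use $ds=(1+f)d\theta$ and $c=1+8a\cos3\theta$. To first order, the second harmonics on the contour are

$$\Pi:\ -3a\cos2\theta,\qquad \omega:\ -3a\sin2\theta,\qquad \zeta:\ -2a\cos2\theta,\qquad \zeta c:\ 6a\cos2\theta .$$

The factor $r$ in Eq. (6) adds no second harmonic at this order, so

$$F_2=-3a+O(a^2).\tag{9}$$

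*3. Walls.* The disturbance stream function of a centered circle decays as $1/r$. Its reflection has velocity $O(C_n^2)$ at the center, a velocity gradient that vanishes there by parity, and second derivatives $O(C_n^4)$. A uniform flow exerts no stress, so at $Y=0$ the correction to Eq. (7) is $O(C_n^4)$.

Stokes reversibility and the reflection symmetries show that a circle has $U_r=0$ for every $Y$ and $C_n$. They also show that at $Y=0$ the part of $U_r$ linear in $f$ involves only $\operatorname{Im}f_n$ with $n$ even.

A tilted ellipse does not drift in Eq. (8), but it does between walls [12]. For $f=\sin2\theta$ and $Y=0$ we have $f\omega_0=\cos5\theta-\cos3\theta$, so the far field of $\psi_1$ is $-\cos3\theta/(2r)$. Now

$$\frac{\cos3\theta}{r}=\int_0^\infty(1-2\alpha|y|)e^{-\alpha|y|}\sin\alpha x\,d\alpha .$$

The reflection of this field is $\int_0^\infty(c_1\cosh\alpha y+c_2\alpha y\sinh\alpha y)\sin\alpha x\,d\alpha$. The conditions $\psi=\psi_y=0$ on the walls give

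$$c_1=\frac{\rho^2-\rho-1+e^{-\rho}}{\rho+\sinh\rho},\qquad\rho=\frac{2\alpha}{C_n}.$$

To leading order the particle is carried by the reflected velocity at its center. The coefficient of $\operatorname{Im}f_2$ in $U_r$ is therefore $JC_n^2+O(C_n^3)$, with

$$J=\frac18\int_0^\infty\frac{\rho\,(\rho^2-\rho-1+e^{-\rho})}{\rho+\sinh\rho}\,d\rho.\tag{10}$$

This constant is positive. Since the denominator lies between $\sinh\rho$ and $2\sinh\rho$,

$$8J>\int_0^\infty\frac{\frac12\rho^3-\rho^2-\rho(1-e^{-\rho})}{\sinh\rho}\,d\rho=\frac{\pi^4}{16}-\frac72\sum_{n\ge1}n^{-3}-\frac{\pi^2}{6}>0.2 .$$

## III. Results and Discussion

We let $a\to0$ while keeping fixed

$$k=\frac{2JC_n^2}{\lambda a^2},\qquad G=\frac1{16\lambda^3a^4},\qquad \delta=\frac1{3\lambda a^2}\left(\frac{C_k}{15a}-1\right).\tag{11}$$

These numbers control the confinement, the viscosity contrast and the flow strength. The variables are $X=2Y/a$ and $w=\lambda f_2$, and a dot denotes $d/d(at)$.

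### A. Reduction to three degrees of freedom

**Result 1.** *Fix a ball in $(X,w)$ space, an integer $j$, and a compact set of parameters with $k,G>0$. For small $a$, the full problem has a locally invariant, exponentially attracting manifold that is a graph over this ball. On it the motion obeys*

$$\dot X=-X+k\operatorname{Im}w,\qquad \dot w=iX(w-1)-1-(\delta+G|w|^2)\,w,\tag{12}$$

*up to a reflection-symmetric error of size $O(a^{1/3})$ in the $C^j$ norm.*

To prove this, set

$$a=\varepsilon^3,\quad\lambda^{-1}=m\varepsilon^4,\quad C_n=\nu\varepsilon,\quad K\equiv\kappa a=\frac1{15(1+\chi\varepsilon^2)},$$

so that $k=2J\nu^2m$, $G=m^3/16$ and $\delta=m\chi/3$. Put $f=ag$, $Y=\varepsilon^2\hat y$ and $T=t/(\lambda a)$. Equations (2)–(7) give

$$\frac{dg_n}{dT}=\Big[in\lambda a\Omega-\frac{nK}{2}(n^2-4+\sigma)\Big]g_n+\tfrac12\delta_{n3}-2i\varepsilon^2\hat y\,\delta_{n2}+\varepsilon^3R_n,\qquad \frac{d\hat y}{dT}=\frac{U}{m\varepsilon^3}.\tag{13}$$

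The remainder $R$ is analytic, including at $\varepsilon=0$. So is $U/\varepsilon^3$, because $U_r$ vanishes with $f$. Moreover, $\lambda a\Omega$ equals $\varepsilon\hat y/m$ plus $\varepsilon^2$ times an analytic function that is odd under reflection.

At $\varepsilon=0$ there is a steady state $\hat y=0$, $g=\cos3\theta$, $\sigma=0$, which we call the base state. There all $R_n$ are real by symmetry, and Eqs. (5) and (9) give $R_2=-1$. The other possible contributions to $R_2$ vanish:

- the correction to $\mathcal D_{in}$ multiplies $p=0$;
- $\nabla E$ has threefold symmetry;
- the wall correction to $F$ is $O(\varepsilon^4)$.

Near the base state, Eq. (1) determines $\operatorname{Re}g_3$ analytically. The constraint in Eq. (4), divided by $a$, determines $\sigma$ analytically, since it is linear in $\sigma$ with a nonzero coefficient. The remaining variables have the linearization

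$$\frac{d\hat y}{dT}=-\frac{\operatorname{Im}g_4}{2m},\qquad \frac{d\operatorname{Im}g_3}{dT}=-\frac{\operatorname{Im}g_3}2,\qquad \frac{dg_n}{dT}=-\frac{n(n^2-4)}{30}g_n\quad(n\ne3).$$

This operator is sectorial on $\mathbb R\times H^{1/2}$, with domain $\mathbb R\times H^{7/2}$. It has a triple zero eigenvalue, with eigenspace $(\hat y,g_2)$, and the rest of its spectrum lies in $(-\infty,-\frac12]$. The nonlinearity is smooth from the domain to the base space.

These are the hypotheses of the center manifold theorem for parabolic equations [13]. It provides a local invariant graph over $(\hat y,g_2)$ that respects the reflection and has any prescribed finite smoothness in the variables and parameters. A solution starting near the graph approaches a nearby solution on it exponentially, as long as the latter remains in the neighborhood.

Let $O_j$ denote terms of degree at least $j$ in $(\varepsilon,\hat y,g_2)$. The vector field has no term linear in $\varepsilon$ alone. Hence $\operatorname{Im}g_3$, $g_{n\ge4}$, the reduced vector field and $p$ are all $O_2$.

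For $n\ge4$, comparing degrees in Eq. (13) gives first $g_n=O_3$ and then $n(n^2-4)g_n/30=\varepsilon^3R_n+O_4$. Since $R_n$ is real at the base state,

$$\operatorname{Im}g_{n\ge4}=O_4.\tag{14}$$

Equation (1) gives $\operatorname{Re}g_3=1-\frac3{16}|g_2|^2+O_3$, whose time derivative is $O_3$. The real part of Eq. (13) for $n=3$ then reads $3K(5+\sigma)\operatorname{Re}g_3=1+O_3$, so

$$K\sigma=\tfrac13\chi\varepsilon^2+\tfrac1{16}|g_2|^2+O_3.$$

For the drift, Eqs. (8) and (10) yield $U=-aY+JC_n^2\operatorname{Im}f_2+\varepsilon^3O_4$. The omitted terms are bounded as follows:

- those linear in $\operatorname{Im}f_{n\ge4}$ are controlled by Eq. (14);
- $C_n^3\operatorname{Im}f_2$, $C_nYf$ and $Y(\operatorname{Re}f_3-a)$ are $\varepsilon^3O_4$ by the scalings;
- those nonlinear in $f$ are $\varepsilon^6$ times an odd function, which vanishes at the base state;
- $\lambda^{-1}U_d[p]=\varepsilon^5O_2$, because $U_d=O(\varepsilon)$.

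Collecting these results,

$$\frac{d\hat y}{dT}=\frac{\varepsilon^2}{m}\left(-\hat y+J\nu^2\operatorname{Im}g_2\right)+O_4,$$

$$\frac{dg_2}{dT}=\Big(\frac{2i\varepsilon\hat y}{m}-\frac{\chi\varepsilon^2}{3}-\frac{|g_2|^2}{16}\Big)g_2-2i\varepsilon^2\hat y-\varepsilon^3+O_4 .$$

Substituting $\hat y=\varepsilon X/2$, $g_2=m\varepsilon w$ and $at=\varepsilon^2T/m$ gives Eq. (12). The remainders become $O(\varepsilon)$ together with their derivatives, which proves Result 1.

### B. Effect of confinement on the steady shapes

**Result 2.** *For $0<k<4$, every solution of Eq. (12) converges to a centered steady state. If also $4\delta^3+27G\neq0$, the same holds for the vesicle at small $a$, for initial data near the manifold of Result 1. For every $k>4$, off-centered steady shapes exist for an open set of $(G,\delta)$.*

Write $w=A+iB$ and $D=\delta+G|w|^2$. The function

$$\mathcal L=\frac{X^2}{2k}+A+\frac\delta2|w|^2+\frac G4|w|^4$$

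has compact sublevel sets, and direct differentiation gives

$$\dot{\mathcal L}=-(1+DA)^2-\Big(DB+\frac X2\Big)^2-\Big(\frac1k-\frac14\Big)X^2.\tag{15}$$

For $k<4$ this vanishes only when $X=B=0$ and $GA^3+\delta A+1=0$. These points are finitely many steady states, so every solution converges to one of them.

At such a state the eigenvalue along $A$ is nonzero if $4\delta^3+27G\ne0$. The $(X,B)$ block has trace $1/A-1$ and determinant $-[1-kA(1-A)]/A$, so all these states are hyperbolic.

To pass to the vesicle, apply Result 1 on a ball containing a large sublevel set of $\mathcal L$, which remains absorbing. The chain recurrent set is upper semicontinuous under perturbation [14], so it stays near the steady states. By hyperbolicity it consists only of their continuations, which are symmetric by uniqueness. Every solution therefore still converges to a centered state.

A steady state with $B\ne0$ must satisfy

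$$X=kB,\qquad D=k(A-1),\qquad \Big(A-\frac12\Big)^2+B^2=\frac14-\frac1k .$$

For $k>4$, any point of this circle with $B\neq0$ is realized by a suitable $\delta$. The Jacobian determinant there is $-2kB^2(k-G)$. For $G\ne k$ these slippers thus persist for nearby parameters and in the full problem. This proves Result 2.

In physical terms, the threshold is $C_n^2=2\lambda a^2/J$.

### C. Transition to chaos via a homoclinic butterfly

We use the term *Lorenz attractor* in the sense of Afraimovich, Bykov and Shilnikov [15]. A return map has an absorbing domain on which it expands one direction and contracts the other, with a discontinuity along the stable manifold of a saddle. These conditions persist under small smooth perturbations of the flow and exclude stable periodic orbits from the domain. They give a transitive attractor with dense saddle periodic orbits and positive topological entropy.

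**Result 3.** *For every sufficiently large $k$, Eq. (12) has a Lorenz attractor for a nonempty open set of $(G,\delta)$ within $O(1/k)$ of $(\frac32,-\frac52)$.*

We use Shilnikov's criterion, as proved by Ovsyannikov and Turaev (Theorem 2 of Ref. [16]). Consider a smooth flow with a reflection symmetry, and suppose that:

(i) A symmetric saddle has eigenvalues $b>0$, $-b$ and $-b'<-b$. The eigenvectors for $b$ and $-b$ are respectively odd and even under the reflection.

(ii) Both unstable separatrices return to the saddle, tangent to the eigenvector for $-b$.

(iii) The separatrix value satisfies $0<|\mathcal A|<2$.

(iv) Two parameters independently split the loops and change the sum of the first two eigenvalues.

Then an adjoining open region of parameters has a Lorenz attractor.

Following Robinson [17] and Ref. [16], we verify these conditions near an integrable limit. Our system has additional nonlinear terms at the order that decides the outcome, so the calculation of Ref. [16] does not cover it.

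*1. The saddle.* Put $h=1/k$ and replace $(G,\delta)$ by $(Z,b)$ through

$$A_0=1+hZ,\qquad G=\frac{b+1/A_0}{2A_0^2},\qquad\delta=-\frac1{A_0}-GA_0^2 .$$

Then $X=0$, $w=A_0$ is steady. Write $w=A_0+h(S+iV)$, $P=V-X$, $u=S+X^2/2$ and $b=2+2h\beta$. Equation (12) becomes exactly

$$\dot X=P,\qquad \dot P=\big(1+Z+u-\tfrac12X^2\big)X-hQV,\qquad \dot u=-bu+h(\beta X^2-N),\tag{16}$$

where

$$Q=\frac Z{A_0}+2GA_0S+hG(S^2+V^2),\qquad N=GA_0(3S^2+V^2)+hGS(S^2+V^2).$$

The reflection is $(X,P,u)\mapsto(-X,-P,u)$.

Let $\ell=hZ/A_0$, and choose $Z=Z(h,\beta)=3+O(h)$ to solve $1+Z=b^2+\ell(b+1)$. The eigenvalues at the origin are then $b$, $-b$ and $-b-\ell$. The first two have eigenvectors $\mathbf e_+=(1,b,0)$ and $\mathbf e_0=(0,0,1)$. Since $\ell>0$ for small $h>0$, condition (i) holds. For bounded $\beta$, $(G,\delta)=(\frac32,-\frac52)+O(h)$.

*2. The homoclinic loops.* In the rest of this subsection $t$ denotes the time of Eq. (16). At $h=0$ there is a loop

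$$X=4\operatorname{sech}2t,\qquad P^2=4X^2-\tfrac14X^4,\qquad u=0,$$

on which

$$Q=3-\tfrac32X^2,\qquad N=\tfrac34X^4+\tfrac{15}2X^2+3XP.$$

The adjoint variational equation has the bounded solution

$$\boldsymbol\Psi=\big(\tfrac12X^3-4X,\;P,\;\varphi\big),\qquad\varphi(t)=\int_t^\infty e^{-2(t'-t)}XP\,dt'.$$

The splitting of the loop is a smooth function $hM(\beta)+O(h^2)$, where the Melnikov integral $M$ pairs $\boldsymbol\Psi$ with the $h$ derivative of the vector field [18]. Terms equal to $P$ times a function of $X$ integrate to zero. After an integration by parts,

$$M=\int_{-\infty}^{\infty}(XPu_1-QP^2)\,dt,$$

where $u_1$ is the bounded solution of $\dot u_1+2u_1=\beta X^2-N$.

Let $v$ be the bounded solution of $\dot v+2v=X^2$. Using $d(XP)/dt=8X^2-\frac34X^4$, one checks that

$$u_1=XP-\tfrac52X^2+\big(\beta-\tfrac{21}2\big)v.\tag{17}$$

We also have

$$\int P^2dt=\frac{64}3,\qquad\int X^2P^2dt=\frac{2048}{15},\qquad\int XPv\,dt=\frac12\int(\ddot v+2\dot v)v\,dt=-\frac12\int\dot v^2dt .$$

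It follows that

$$M(\beta)=\frac{832}{3}-\frac12\Big(\beta-\frac{21}2\Big)\int\dot v^2dt .\tag{18}$$

Thus $M$ has a simple zero $\beta_*$, and $\Delta\equiv\beta_*-\frac{21}2$ is strictly positive. The implicit function theorem gives $\beta(h)\to\beta_*$ for which Eq. (16) has a homoclinic loop $\boldsymbol\Gamma$, together with its mirror image.

At fixed small $h>0$, varying $\beta$ with $Z=Z(h,\beta)$ splits the loops at a nonzero rate and keeps the eigenvalue sum zero. Varying $Z$ alone changes that sum at a nonzero rate. This is condition (iv).

*3. The direction of return.* The saddle remains hyperbolic at $h=0$, with eigenvalues $2,-2,-2$. Hence $\boldsymbol\Gamma$ and its bounded adjoint solution $\boldsymbol\Psi$ depend continuously on $h\ge0$, and both are uniformly $O(e^{-3|t|/2})$. Equation (16) gives

$$C\equiv\lim_{t\to\infty}e^{bt}u=h\int_{-\infty}^\infty e^{bt}(\beta X^2-N)\,dt.$$

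The factor $\beta X^2-N$ is at least quadratic in $\boldsymbol\Gamma$, so dominated convergence applies. By Eq. (17),

$$\lim_{h\to0}\frac Ch=\lim_{t\to\infty}e^{2t}u_1=\Delta\int e^{2t}X^2dt=8\pi\Delta>0.\tag{19}$$

For small $h>0$, therefore, $C\ne0$ and both loops return along $\mathbf e_0$. This is condition (ii).

*4. The separatrix value.* For $h>0$ the eigenvalues are simple, and the Jacobian along $\boldsymbol\Gamma$ converges exponentially. The variational equation thus has a solution $\boldsymbol\xi$ with

$$e^{bt}\boldsymbol\xi\to\mathbf e_0\quad(t\to-\infty),\qquad e^{-bt}\boldsymbol\xi\to c_+\mathbf e_+\quad(t\to+\infty).$$

The area element $\dot{\boldsymbol\Gamma}\times\boldsymbol\xi$ has finite limits at both ends, and $|\mathcal A|$ is the ratio of its final to its initial magnitude [16].

We have $e^{-bt}\dot{\boldsymbol\Gamma}\to c_-\mathbf e_+$ at $-\infty$ and $e^{bt}\dot{\boldsymbol\Gamma}\to-bC\mathbf e_0$ at $+\infty$. Since $\boldsymbol\Psi\cdot\boldsymbol\xi$ is constant, $c_+L_+=L_-$, where

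$$L_-=\lim_{t\to-\infty}e^{-bt}\boldsymbol\Psi\cdot\mathbf e_0,\qquad L_+=\lim_{t\to+\infty}e^{bt}\boldsymbol\Psi\cdot\mathbf e_+.$$

Each of $c_-$, $L_-$ and $L_+$ is the limit of a weighted eigencomponent whose time derivative is uniformly $O(e^{(b-3)|t|})$ on the relevant half-line. They are therefore continuous at $h=0$. There the explicit solutions give

$$c_-=16,\qquad L_+=-64,\qquad L_-=\int e^{-2t}XP\,dt=8\pi .$$

Combining these values with Eq. (19),

$$|\mathcal A|=\left|\frac{bCL_-}{c_-L_+}\right|=\frac{\pi^2\Delta}{8}\,h+o(h).\tag{20}$$

This lies in $(0,2)$ for small $h>0$, which is condition (iii). Result 3 is proved.

### D. The chaotic region of the phase diagram

Choose parameters given by Result 3, and a ball containing the absorbing region of the attractor. The attractor survives both small changes of $(k,G,\delta)$ and the error term of Result 1. Since the invariant manifold attracts nearby solutions, we obtain our main result.

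**Result 4.** *There are $a_0>0$ and a nonempty open set $\mathcal U$ of triples $(k,G,\delta)$ such that the full vesicle problem has a Lorenz attractor whenever $0<a<a_0$, $(k,G,\delta)\in\mathcal U$, and*

$$\tau=\frac1{1+2a^2},\qquad\lambda=(16Ga^4)^{-1/3},\qquad C_n^2=\frac{k\lambda a^2}{2J},\qquad C_k=15a\,(1+3\delta\lambda a^2).\tag{21}$$

*These values form an open set in $(\tau,\lambda,C_k,C_n)$. An open set of initial shapes and positions is drawn into the absorbing region of the attractor.*

With $G\approx\frac32$ and $\delta\approx-\frac52$, the chaotic region lies near $\lambda=(24a^4)^{-1/3}$, slightly below $C_k=15a$. The attractor stays close to the two loops. The vesicle thus makes aperiodic excursions to either side of the centerline, with amplitude close to $2aR_0$.

Chaos is not the only possible outcome at these parameters. The cubic $GA^3+\delta A+1$ always has a negative root, and the linearization in Sec. III B shows that this centered state is stable for every $k$. The initial condition therefore decides between steady and chaotic motion.

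## IV. Concluding remarks

We have shown that a passive vesicle in a steady, inertia-free channel flow can have a robust strange attractor. Equation (12) identifies the mechanism. The curvature of the flow stores most of the excess perimeter in the third harmonic, and near $C_k=15a$ the resulting tension leaves the elliptical mode almost neutral. A lateral displacement exposes this mode to vorticity, which tilts it. The walls then convert the tilt into lateral drift. In the regime studied here this last step is indispensable, since for $k<4$ the motion relaxes to a centered shape.

The proof gives no numerical value for $a_0$, and the chaotic region it constructs is thin. It does not establish the subharmonic cascade reported at $\lambda=1$ and $\tau=0.6$ in Ref. [3], and whether the two chaotic regions are connected remains open. Equation (21) gives a starting point for a numerical continuation. An extension to three dimensions would have to include all five second-order harmonics and two lateral coordinates.
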